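\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,fullpage,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{coro}[lemma]{Corollary}

\newcommand{\QED}{\mbox{}\hfill\rule{5.6pt}{6pt}\medskip\par}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fN}{\mathfrak N}
\newcommand{\sv}{\mathsf v}
\newcommand{\Hfree}{H_{\mathrm{free}}}
\newcommand{\Tr}{\operatorname{Tr}}
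\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\one}{\mathbf 1}

\title{Asymptotic Completeness for Infrared-Critical Quantum Impurities:\\
Ohmic Spin-Boson, Kondo and Anderson Models at Any Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite-level quantum system is coupled to the quantized wave equation through a compactly
supported form function. In the case that produces friction, the model is infrared critical
(Ohmic): the Hamiltonian may have no eigenvector, and the emitted radiation may not be described by
Fock space. We prove that, for every irreducible system and every coupling strength, the outgoing
radiation is complete. It generates all operators, up to a finite multiplicity which we bound
explicitly. Every state, pure or mixed, converges locally in norm to a ground state, and the
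spectrum is absolutely continuous above its infimum. The proof rests on Huygens' principle and the
positivity of the energy. It yields the same conclusions for the Kondo and Anderson models with
linear dispersion and a smeared contact.
\end{abstract}

\vspace*{.3cm}
{\small
\noindent{\bf Keywords.} Open quantum systems. Infrared problem. Asymptotic completeness. Relaxation.
\\[.2cm]
\noindent{\bf Math.~Subject Classification.} 81U99, 81T10, 46L60, 35Q40.}

\section{Introduction}

A basic question about open quantum systems is whether a small system, coupled in a conservative
way to a field, radiates its excess energy and settles in its ground state. Goudon \cite{Go} has
recently studied it for an $N\times N$ density matrix $\rho$ and a classical field $\psi$ on $\R^3$,
in the line of the Hamiltonian models of friction \cite{BdB,CL}:
\begin{equation}\label{classical}
i\hbar\dot\rho=[\Hfree+\Phi V,\rho],\qquad \Phi=\int_{\R^3}\sigma\psi\ud z,\qquad
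(\partial_t^2-c^2\Delta)\psi=-c^2\sigma\Tr(\rho V).
\end{equation}
Here $\sigma$ is smooth and compactly supported. The answer in \cite{Go} is positive for weakly
coupled V-systems started from a pure state of low energy. It is negative for mixed states, and for
ladder systems it is negative even for pure states. Both obstructions reflect the classical nature
of the field. It only feels the mean value $\Tr(\rho V)$, so there is no spontaneous emission.

We answer the question for the same system when the field is quantized. The Hamiltonian is then
\begin{equation}\label{Hintro}
H=\Hfree\otimes1+1\otimes \mathrm d\Gamma(|k|)+V\otimes\big(a(v)+a^*(v)\big),\qquad
v(k)=\frac{\widehat\sigma(k)}{\sqrt{2|k|}} .
\end{equation}
The friction coefficient in \cite{Go} is $\frac1{4\pi}(\int\sigma)^2$. It is positive exactly when
$v$ behaves like $|k|^{-1/2}$ at the origin, and \eqref{Hintro} is then the \emph{Ohmic} spin-boson
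model of \cite{Leg}, with $N$ levels. Since $v/|k|\notin L^2$, this is also the regime of the
infrared catastrophe. Ground states may lie outside Fock space, and for two levels they undergo a
phase transition as the coupling increases \cite{BHKP,HH,HHS,Sp89}.

The full description of radiative decay is known as asymptotic completeness \cite{HS}. It is
established for massive fields or with an infrared cutoff \cite{DG99,FGS}, and for the harmonic
oscillator and its small perturbations \cite{Ar,Sp97}. For the massless spin-boson model,
relaxation was proved by De Roeck and Kupiainen \cite{DK}, and completeness by Faupin and Sigal
\cite{FS} and by De Roeck, Griesemer and Kupiainen \cite{DGK}; see also \cite{Ge}. These theorems
assume a small coupling, the Fermi Golden Rule and, above all, a form factor less singular than
$|k|^{-1/2}$. They rely on bounds for the number of emitted bosons, and conclude that the outgoing
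field is of Fock type. In the Ohmic case this conclusion is false in general. Derezi\'nski and
G\'erard \cite{DG04} exhibited non-Fock coherent sectors in infrared divergent models, and left
completeness open. We know of no completeness theorem for an interacting Ohmic model, however
small the coupling. The fermionic relatives of \eqref{Hintro} are the Kondo and Anderson models.
There, the Bethe Ansatz treats integrable point contacts \cite{AFL}, while rigorous scattering
theory relies on expansions in a small interaction \cite{CMP,FMU}.

Since the representation of the outgoing field cannot be prescribed in advance, we express
completeness through the von Neumann algebra that this field generates, as in \cite{DT}.
An operator which commutes with this algebra describes information that is never radiated. We show
that such operators form a finite dimensional algebra, whose states determine the final ground
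state.

No boson is counted in the proof. The setting is an operator algebra version of the Lax--Phillips
scheme \cite{LP}; a related scheme for quantum Markov chains is due to K\"ummerer and Maassen
\cite{KM}. The use of Huygens' principle, and the idea that infrared clouds are harmless inside a
future light cone, come from Buchholz \cite{Bu} and Buchholz and Roberts \cite{BuR}. Our key estimate
says that a conserved event which is invisible to the outgoing field, and can occur at bounded
energy, has a definite probability in the vacuum. Hence there are few such events. This was
suggested by the relative entropy form of the Bekenstein bound \cite{Ca,CF}, but our proof only
needs the two-constants theorem. We then exclude stable excited states by analyticity arguments in
the style of Borchers \cite{Bo67,Bo92}.

Section~\ref{sec:prelim} defines the model and its asymptotic fields, and Section~\ref{sec:results}
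states the results. Section~\ref{sec:alg} proves a general theorem on local perturbations of a
field that obeys Huygens' principle. It is applied to the wave field in Section~\ref{sec:wave}, and
to fermions in Section~\ref{sec:fermi}. Section~\ref{sec:comm} returns to \eqref{classical} and
says what remains open. In short, at any coupling:
\begin{itemize}
\item the Hilbert space is a finite sum of irreducible representations of the outgoing field;
\item every state relaxes to a ground state, including mixed states and ladder systems, with no
Golden Rule and no condition on the zeros of $\widehat\sigma$;
\item there is no singular spectrum above the ground state energy;
\item these three conclusions also hold for the Anderson and multichannel Kondo models, when the
Fourier transform of the contact does not vanish.
\end{itemize}
Under an explicit weak coupling condition there is a single representation. For the weakly coupled
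two-level Ohmic model this gives unitary wave operators in the usual sense.

\section{Preliminaries}\label{sec:prelim}

Inner products are antilinear in the first argument. We write $M_N$ for the $N\times N$ matrices,
$\cM'$ for the commutant of $\cM$, and $\|\varphi\|_{\cM}$ for the norm of the restriction of a
functional $\varphi$ to $\cM$. Factors $\otimes1$ are often omitted. We take $\hbar=c=1$, which
amounts to dividing $\Hfree$ by $\hbar c$ and $V$ by $\sqrt{\hbar c}$.

\subsection{The quantized model}

Let $\cF$ be the symmetric Fock space over $\mathfrak h=L^2(\R^3,\mathrm dk/(2\pi)^3)$, with
vacuum $\Omega$ and free Hamiltonian $P=\mathrm d\Gamma(|k|)$. For $f\in\mathfrak h$, let $\Phi(f)$
be the self-adjoint closure of $a(f)+a^*(f)$, and set $W(f)=e^{i\Phi(f)}$ and $f_t=e^{-it|k|}f$.
Thus
\[
[\Phi(f),\Phi(g)]=2i\operatorname{Im}\langle f,g\rangle,\qquad e^{-itP}W(f)e^{itP}=W(f_t).
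\]
We allow several couplings. Given Hermitian matrices $\Hfree,V_1,\dots,V_m$, which need not
commute, we consider on $\cH=\C^N\otimes\cF$ the operator
\begin{equation}\label{defH}
H=\Hfree+P+\sum_{a=1}^mV_a\otimes\Phi(v_a),\qquad v_a=\frac{\widehat\sigma_a}{\sqrt{2|k|}} .
\end{equation}
The $\sigma_a$ are real, smooth and supported in $\{|z|\le R\}$. We assume that
\begin{gather}
\text{$\widehat\sigma_1,\dots,\widehat\sigma_m$ are linearly independent on some sphere
$\{|k|=\omega\}$, $\omega>0$;}\label{hyp_sig}\\
\text{only scalar matrices commute with all of $\Hfree,V_1,\dots,V_m$.}\label{hyp_irr}
\end{gather}
For $m=1$, \eqref{hyp_sig} just says $\sigma\not\equiv0$. If moreover $\Hfree$ is diagonal with
distinct eigenvalues, \eqref{hyp_irr} says that the transition graph of $V$ is connected.

By the Kato--Rellich theorem, $H$ is self-adjoint on $\Dom(P)$ and bounded below. Let $E_0$ be the
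infimum of its spectrum and let $\omega_0\le\omega_1\le\dots$ be the eigenvalues of $\Hfree$, with
$\Hfree e_0=\omega_0e_0$, $|e_0|=1$. The size of the coupling is measured by
\[
\sv=\sum_{a=1}^m\sqrt{\frac{\kappa_a}2}\,\|V_a\|,\qquad
\kappa_a=\int_{\R^3}\frac{|\widehat\sigma_a(k)|^2}{|k|^2}\frac{\mathrm dk}{(2\pi)^3}.
\]

\begin{lemma}\label{lem:energy}
Every unit vector $\xi\in\Dom(P)$ satisfies
\[
\langle\xi,(\Hfree-\omega_0)\xi\rangle+\big(\|P^{1/2}\xi\|-\sv\big)^2
\le\sv^2+\langle\xi,(H-E_0)\xi\rangle .
\]
\end{lemma}

\noindent{\bf Proof.}
Since $\|a(v_a)\xi\|\le\sqrt{\kappa_a/2}\,\|P^{1/2}\xi\|$, the expectation of the interaction is at
least $-2\sv\|P^{1/2}\xi\|$. Complete the square, and note that the trial vector $e_0\otimes\Omega$
gives $E_0\le\omega_0$.
\QED

\subsection{Huygens' principle and asymptotic fields}

Let $\fd(r)$ be the real space of the functions $f=(\widehat w_1+i|k|\widehat w_0)/\sqrt{2|k|}$,
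where $w_0,w_1$ are real, smooth and supported in $\{|z|\le r\}$. In particular $v_a\in\fd(R)$. The
union $\fd$ of these spaces is dense in $\mathfrak h$, so the $W(f)$, $f\in\fd$, act irreducibly on
$\cF$. Multiplication by $e^{it|k|}$ acts on $(w_0,w_1)$ as the free wave flow acts on Cauchy data,
and it preserves $\fd$. Moreover $2\operatorname{Im}\langle f,f'\rangle=\int(w_1w_0'-w_0w_1')\ud z$.
Huygens' principle therefore gives
\begin{equation}\label{huygens}
\operatorname{Im}\langle f_t,f'\rangle=0\quad\text{for }f\in\fd(r),\ f'\in\fd(r'),\ |t|\ge r+r'.
\end{equation}
The observables located in the ball of radius $r$ form the algebra
\[
\fL(r)=M_N\otimes\{W(f),\ f\in\fd(r)\}''.
\]
Throughout the paper we write
\[
\alpha_t(B)=e^{itH}Be^{-itH},\qquad\alpha^0_t(B)=e^{itP}Be^{-itP},\qquad\xi_t=e^{-itH}\xi
\quad(\xi\in\cH).
\]

\begin{lemma}\label{lem:asympt}
Let $f\in\fd(r)$ and $\gamma_{a,f}(s)=2\operatorname{Im}\langle f_s,v_a\rangle$. The function
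$\gamma_{a,f}$ vanishes for $|s|\ge r+R$. For $\pm t\ge r+R$, the operator $\alpha_t(\Phi(f_t))$
equals
\begin{equation}\label{Phipm}
\Phi_\pm(f)=\Phi(f)+T_\pm(f),\qquad
T_\pm(f)=\sum_{a=1}^m\int_0^{\pm\infty}\gamma_{a,f}(s)\,\alpha_s(V_a)\ud s .
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
The first assertion is \eqref{huygens}. For $\xi,\eta\in\Dom(P)$ the commutation relations give
\[
\frac{\mathrm d}{\mathrm dt}\langle\xi_t,\Phi(f_t)\eta_t\rangle
=\sum_a\gamma_{a,f}(t)\langle\xi_t,V_a\eta_t\rangle.
\]
Integration yields \eqref{Phipm} on $\Dom(P)$. This space is invariant under $e^{itH}$ and is a core
for all $\Phi(f_t)$, and $T_\pm(f)$ is bounded. So the identity holds between self-adjoint
operators.
\QED

The outgoing and incoming Weyl operators $W_\pm(f)=e^{i\Phi_\pm(f)}$, $f\in\fd$, satisfy the Weyl
relations and evolve freely: $\alpha_{-t}(W_\pm(f))=W_\pm(f_t)$.

\subsection{Some classical tools}

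We use two facts on bounded analytic functions and Hardy spaces \cite[Chapter~II]{Ga}, and two
facts on a von Neumann algebra $\cM$ \cite[Theorem~3.2.46, Corollary~3.2.47]{BR}.
\begin{itemize}
\item {\it Two-constants theorem.} Let $F$ be continuous on $\{\operatorname{Im}z\le0\}$ and
holomorphic inside, with $|F|\le1$ everywhere and $|F|\le M$ on $[2R,\infty)$. Then for $y>0$,
\begin{equation}\label{twoconst}
|F(-iy)|\le M^{\theta(y)},\qquad\theta(y)=\frac1\pi\arctan\frac y{2R}.
\end{equation}
\item {\it F.~and M.~Riesz theorem.} If a complex measure $\mu$ on $\R$ satisfies
$\int e^{it\lambda}\ud\mu(\lambda)=0$ for all $t$ in a half-line, then $\mu$ is absolutely
continuous. If it also vanishes on a nonempty open interval, then $\mu=0$.
\item {\it Borchers--Arveson theorem.} If $H$ is bounded below and $\alpha_t(\cM)=\cM$ for all
$t$, then the $\alpha_t$ are inner automorphisms of $\cM$. In particular they act trivially if $\cM$
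is abelian.
\item {\it Kadison--Sakai theorem.} Every derivation of $\cM$ has the form $X\mapsto[Y,X]$ with
$Y\in\cM$.
\end{itemize}
We also need the following standard observation; compare \cite{Arv}.

\begin{lemma}\label{lem:mart}
Let the von Neumann algebras $\cM_t$, $t\ge0$, decrease to $\cM_\infty$, and let $\varphi$ be a normal
functional on $\cM_0$ which vanishes on $\cM_\infty$. Then $\|\varphi\|_{\cM_t}\to0$.
\end{lemma}

\noindent{\bf Proof.}
Choose $B_t$ in the unit ball of $\cM_t$ with $\varphi(B_t)=\|\varphi\|_{\cM_t}$. These numbers
decrease with $t$. Any $\sigma$-weak cluster point of $B_t$ lies in $\cM_\infty$, so their limit is $0$.
\QED

\section{Large time behavior}\label{sec:results}

We say that a vector or a density operator has \emph{energy at most $E$} if it is carried by
$\Ran\one_{H\le E}$. Since $E_0$ need not be an eigenvalue, ground states have to be understood as
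functionals.

\begin{defin}\label{def:gs}
A state on $\bigcup_r\fL(r)$ is a \emph{ground state} if it is the limit, in norm on each $\fL(r)$,
of a sequence of density operators $\varrho_\ell$ on $\cH$ with energy at most $E_0+1/\ell$.
\end{defin}

Our main result is the following. There is no condition on $\sv$, nor on $\int\sigma_a$.

\begin{theo}\label{th:main}
Assume \eqref{hyp_sig} and \eqref{hyp_irr}.
\begin{enumerate}
\item[(i)] {\rm Completeness.} There are finitely many integers $d_s\ge1$, with
\[
d:=\sum_sd_s\le N^2\exp(16\pi R\,\sv^2),
\]
and a unitary identification
\[
\cH=\bigoplus_s\C^{d_s}\otimes\cH_s,\qquad W_+(f)=\bigoplus_s1\otimes W_s(f),\qquad
H=E_0+\bigoplus_s1\otimes H_s .
\]
The $W_s$ are irreducible and pairwise inequivalent representations of the Weyl relations. The
operator $H_s$ generates the free wave dynamics in $W_s$, and its spectrum starts at $0$. The
representation $W_s$ is the Fock one if and only if $H_s$ has an eigenvector.
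\item[(ii)] {\rm Relaxation.} For every density operator $\varrho$ on $\cH$ there is a ground state
$\varphi^\infty$ such that, for all $r$,
\[
\lim_{t\to+\infty}\ \sup_{B\in\fL(r),\ \|B\|\le1}
\big|\Tr(e^{-itH}\varrho\,e^{itH}B)-\varphi^\infty(B)\big|=0 .
\]
It depends only on the restriction of $\varrho$ to the algebra $\bigoplus_sM_{d_s}\otimes1$.
\item[(iii)] {\rm Spectrum.} The spectrum of $H$ in $(E_0,\infty)$ is purely absolutely continuous.
\end{enumerate}
\end{theo}

The same statements hold for $W_-$ and $t\to-\infty$, since time reversal turns \eqref{defH} into the
model with complex conjugate matrices. Assertion (i) implies completeness in the form used in
\cite{FS}, with the bound states replaced by $d$ vectors of almost minimal energy.

\begin{coro}\label{cor:schr}
Assume \eqref{hyp_sig} and \eqref{hyp_irr}. For every $\delta>0$ there are vectors
$\xi^1,\dots,\xi^d$ with energy at most $E_0+\delta$ and the following property. For all
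$\xi\in\cH$ and $\epsilon>0$ there are finitely many $z_{j\ell}\in\C$ and $f^{j\ell}\in\fd$ such
that
\[
\Big\|e^{-itH}\xi-\sum_{j,\ell}z_{j\ell}\,W(e^{-it|k|}f^{j\ell})\,e^{-itH}\xi^j\Big\|\le\epsilon
\quad\text{for all large }t .
\]
\end{coro}

The counterpart of the unknown in \eqref{classical} is the reduced density matrix
$\rho(t)=\Tr_{\cF}(e^{-itH}\varrho\,e^{itH})$.

\begin{coro}\label{cor:rho}
Assume \eqref{hyp_sig} and \eqref{hyp_irr}. For every $\varrho$, the matrix $\rho(t)$ has a limit
$\rho^\infty$, and $\Tr(\rho^\infty\Hfree)\le\omega_0+\sv^2$. Given the $V_a$ and $\sigma_a$, if
$\Hfree$ lies outside a Lebesgue null set of Hermitian matrices, then $\rho^\infty$ is the gradient
of $E_0$ with respect to $\Hfree$. In that case it does not depend on $\varrho$.
\end{coro}

\begin{coro}\label{cor:weak}
Assume \eqref{hyp_sig}, \eqref{hyp_irr}, $\omega_1>\omega_0$ and
\begin{equation}\label{small}
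\sv^2\Big(\frac1{\omega_1-\omega_0}+8R\Big)<\frac1{16}.
\end{equation}
Then $d=1$: the outgoing field is irreducible, and all states relax to the same ground state. If in
addition $H$ has a normalized eigenvector $\Psi_0$, then the wave operators
$W(f)\Omega\mapsto W_\pm(f)\Psi_0$ are unitary from $\cF$ onto $\cH$ and intertwine $E_0+P$ with $H$.
\end{coro}

For $N=2$, $m=1$ and $V$ off-diagonal in the eigenbasis of $\Hfree$, Hasler and Herbst \cite{HH}
proved that $E_0$ is an eigenvalue at small coupling, with no infrared regularization. The weakly
coupled Ohmic spin-boson model thus has a unitary scattering matrix on Fock space.

\section{The algebraic framework}\label{sec:alg}

\subsection{Assumptions and statement}

In this Section $\cF$ is any separable Hilbert space, $\cH=\C^N\otimes\cF$, and $H$ is a self-adjoint
operator on $\cH$. We keep the notation $\alpha_t,\alpha^0_t,\xi_t,E_0$. The field is described by an
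operator $P$, a unit vector $\Omega$ and a von Neumann algebra $\cA$ on $\cF$, such that:
\begin{enumerate}
\item[(H1)] $P$ is self-adjoint, $P\ge0$ and $P\Omega=0$;
\item[(H2)] the algebras $\cA_t=e^{itP}\cA e^{-itP}$ increase with $t$, and
$\bigcap_t\cA_t=\bigcap_t\cA_t'=\C1$.
\end{enumerate}
For the wave field, $\cA_t$ will be the algebra of the past light cone with apex $(t,0)$.

To include fermions we allow self-adjoint unitaries $\Gamma$ on $\cF$ and $\Gamma_0$ on $\C^N$, where
$\Gamma$ fixes $\Omega$, commutes with $P$ and satisfies $\Gamma\cA\Gamma=\cA$. For a bounded
operator $A$ on $\cF$ we set
\[
\iota(A)=\tfrac12(1+\Gamma_0)\otimes A+\tfrac12(1-\Gamma_0)\otimes\Gamma A\Gamma .
\]
This is a normal $*$-homomorphism, and $\iota(A)=1\otimes A$ when $A$ commutes with $\Gamma$. For
bosons, $\Gamma=1$. We put $\nu=1$ if $\Gamma=1$, and $\nu=2$ otherwise.

Fix $R>0$. The radiation which has already left the system, and the radiation which has not yet
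reached it, are described by
\[
\cO=1\otimes\cA_{-R},\qquad\cI=\iota(\cA_R').
\]
Our assumptions on $H$ are:
\begin{enumerate}
\item[(H3)] for $t\ge0$, $\alpha_{-t}=\alpha^0_{-t}$ on $\cO$ and $\alpha_t=\alpha^0_t$ on $\cI$;
\item[(H4)] $H$ is bounded below, and $p(E):=\|P^{1/2}\one_{H\le E}\|^2$ is finite for all $E$.
\end{enumerate}

\begin{rmk}\label{rmk:trotter}
Suppose that $H=P+K$ on $\Dom(H)=\Dom(P)\subset\Dom(K)$, where $K$ is self-adjoint and the $e^{isK}$
commute with $\cO$ and $\cI$. Then (H3) follows from Trotter's formula, because for $t\ge0$ we have
$\alpha^0_{-t}(\cO)\subset\cO$ and $\alpha^0_t(\cI)\subset\cI$.
\end{rmk}

Let $\cM_+$ and $\cM_-$ be the von Neumann algebras generated by all $\alpha_t(\cO)$ and all
$\alpha_t(\cI)$ respectively, $t\in\R$. We shall work on
\[
\cN=\cO'=M_N\otimes\cA_{-R}',\qquad\cN_t=\alpha_t(\cN),\qquad\fN=\bigcup_{t\in\R}\cN_t .
\]
Note that $\cI\subset\cN$. By (H3), the $\cN_t$ decrease with $t$, and
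\begin{equation}\label{Nt}
\cN_{-t}=M_N\otimes\cA_{-R-t}'\quad(t\ge0),\qquad\bigcap_t\cN_t=\cM_+'.
\end{equation}
The conserved quantities in $\cN$ form the von Neumann algebra
\[
\cC=\{X\in\cN,\ \alpha_t(X)=X\text{ for all }t\}\subset\cM_+'.
\]
For a nonzero projection $Q\in\cC$, let $E(Q)$ be the infimum of the spectrum of $H$ on $\Ran Q$.

\begin{theo}\label{th:abs}
Assume (H1)--(H4). The identity is the sum of a family $(Q_j)_{j\in J}$ of orthogonal minimal
projections of $\cC$. Set $D=\sum_jE(Q_j)Q_j$, and let $H_+\ge0$ be the direct sum of the
restrictions of $H-E(Q_j)$ to $\Ran Q_j$.
\begin{enumerate}
\item[(a)] For every $E$, at most $\nu N^2e^{4\pi Rp(E)}$ indices $j$ satisfy $E(Q_j)<E$. The
operator $D$ does not depend on the family $(Q_j)$, and its spectral projections are central in $\cC$.
\item[(b)] We have $e^{itH_+}\in\cM_+$, and $H_+$ is purely absolutely continuous on $(0,\infty)$.
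\item[(c)] The spectral projections of $D$ commute with both $\cM_+$ and $\cM_-$.
\item[(d)] Suppose that $D$ is scalar. Then $D=E_0$, and $\cM_+'=\cC$ is finite dimensional. For every
density operator $\varrho$, the states $\Tr(\varrho\,\alpha_t(\cdot))$ converge in norm on each
$\cN_r$ as $t\to+\infty$. The limit depends only on the restriction of $\varrho$ to $\cC$. It is also
the limit, in the same sense, of density operators $\varrho_\ell$ with energy at most $E_0+1/\ell$.
\end{enumerate}
\end{theo}

So the energy splits into the energy $H_+$ of the outgoing radiation and a discrete part $D$ which no
incoming or outgoing wave can change. In the applications it only remains to check that $D$ is scalar.

\subsection{The key estimate}

For a unit vector $\xi\in\cH$ and $t\ge0$, set
\[
\varepsilon_\xi(t)=\sup\big\{|\langle\xi_t,\iota(A)\xi_t\rangle-\langle\Omega,A\Omega\rangle|,\
A\in\cA_R',\ \|A\|\le1\big\}.
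\]
By (H3), this is the norm on $\cA'_{R+t}$ of the functional
$A\mapsto\langle\xi,\iota(A)\xi\rangle-\langle\Omega,A\Omega\rangle$. Hence (H2) and
Lemma~\ref{lem:mart} give
\begin{equation}\label{eps}
\lim_{t\to+\infty}\varepsilon_\xi(t)=0 .
\end{equation}
In words, the incoming field eventually is in the vacuum. The positivity of $P$ carries part of this
information across the interaction region.

\begin{proposition}\label{prop:key}
Let $u_1,\dots,u_n\in\C^N$ be orthonormal, let $\chi$ project onto their span, and set
$\tau_\chi(X)=\sum_{i=1}^n\langle u_i\otimes\Omega,X\,u_i\otimes\Omega\rangle$. For every unit vector
$\xi$, every $B\in\cN$ with $\|B\|\le1$, and all $y>0$, $t\ge0$, we have
\begin{equation}\label{key}
\|Be^{-yP}\chi\,\xi_t\|^2\le\big(\nu n\,\tau_\chi(B^*B)+\nu n^2\varepsilon_\xi(t)\big)^{\theta(y)}.
\end{equation}
\end{proposition}

\noindent{\bf Proof.}
The function $F(z)=Be^{-izP}\chi\xi_t$ is continuous and bounded by $1$ on $\{\operatorname{Im}z\le0\}$,
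and holomorphic inside. Let $s\ge2R$. The operator $X=\alpha^0_s(B^*B)$ satisfies $0\le X\le1$ and
belongs to $M_N\otimes\cA'_{s-R}\subset M_N\otimes\cA_R'$. Let $X_{ii}\in\cA_R'$ be its diagonal entry
along $u_i$, and let $Y_0=\sum_{i\le n}X_{ii}$. Writing $\chi\xi_t=\sum_{i\le n}u_i\otimes\eta_i$, we
get from the Cauchy--Schwarz inequality
\[
\|F(s)\|^2=\Big\|\sum_{i\le n}X^{1/2}(u_i\otimes\eta_i)\Big\|^2
\le n\sum_{i\le n}\langle\eta_i,X_{ii}\eta_i\rangle\le n\langle\xi_t,(1\otimes Y_0)\xi_t\rangle .
\]
Set $Y=Y_0$ if $\Gamma=1$, and $Y=Y_0+\Gamma Y_0\Gamma$ otherwise. Then $Y\in\cA_R'$ and
\[
1\otimes Y_0\le\iota(Y),\qquad\|Y\|\le\nu n,\qquad\langle\Omega,Y\Omega\rangle=\nu\,\tau_\chi(B^*B),
\]
the last identity because $P\Omega=0$. Thus
$\|F(s)\|^2\le\nu n\,\tau_\chi(B^*B)+\nu n^2\varepsilon_\xi(t)$ for all $s\ge2R$. We conclude by
applying \eqref{twoconst} to $\langle\eta,F(z)\rangle$ for every unit vector $\eta$.
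\QED

Until Section~\ref{sec:wave} we take $\chi=1$ and write $\tau$ for $\tau_\chi$, so that $\tau(1)=N$.

\begin{coro}\label{cor:bek}
If $Q\in\cC$ is a nonzero projection and $E(Q)<E$, then $\nu N\,\tau(Q)\ge e^{-4\pi Rp(E)}$.
\end{coro}

\noindent{\bf Proof.}
Pick a unit vector $\xi\in\Ran Q$ with energy at most $E$. Since $Q\xi_t=\xi_t$, Jensen's inequality
gives
\[
\|Qe^{-yP}\xi_t\|\ge\langle\xi_t,e^{-yP}\xi_t\rangle\ge e^{-yp(E)}.
\]
Letting $t\to\infty$ in \eqref{key}, we obtain $\nu N\tau(Q)\ge e^{-2yp(E)/\theta(y)}$. Finally
$y/\theta(y)\to2\pi R$ as $y\to0$.
\QED

\noindent{\bf Construction of the $Q_j$ and proof of (a).}
Let $Q\in\cC$ be a nonzero projection and $E>E(Q)$. Suppose that $Q$ dominates no minimal projection.
A maximal abelian subalgebra of $Q\cC Q$ then has no minimal projection either, so $\tau$ defines a
non-atomic finite measure on it. We can thus split $Q$ into finitely many projections $Q'\in\cC$, each
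with $\nu N\tau(Q')<e^{-4\pi Rp(E)}$. One of them has $E(Q')=E(Q)$, which contradicts
Corollary~\ref{cor:bek}. Consequently a maximal orthogonal family $(Q_j)$ of minimal projections has
sum $1$. The bound in (a) follows from Corollary~\ref{cor:bek} and $\sum_j\tau(Q_j)=N$.

If $Q,Q'$ are minimal and $Q\cC Q'\ne\{0\}$, then a partial isometry of $\cC$ maps $\Ran Q'$ onto
$\Ran Q$. It commutes with $H$, so $E(Q)=E(Q')$. Hence the spectral projections of $D$ are central in
$\cC$, and $DQ=E(Q)Q$ for every minimal projection $Q$. This characterizes $D$.
\QED

\subsection{Stationary states}

We call \emph{stationary} a normal state $\varphi$ on $\cN$ such that $\varphi\circ\alpha_t=\varphi$ for
$t\ge0$. It extends uniquely to an $\alpha$-invariant state on $\fN$, which is normal on each $\cN_t$.
In general it is not normal on the algebra of all bounded operators; this is how the infrared problem
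shows up.

\begin{lemma}\label{lem:stat}
\begin{enumerate}
\item[(1)] Two stationary states which agree on $\cC$ are equal.
\item[(2)] Let $\xi$ be a unit vector with energy at most $E$. The limit
\[
\varphi_\xi(B)=\lim_{T\to\infty}\frac1T\int_0^T\langle\xi_t,B\xi_t\rangle\ud t,\qquad B\in\fN,
\]
exists and is a stationary state. It agrees with $\langle\xi,\cdot\,\xi\rangle$ on $\cC$, and
$\varphi_\xi(\iota(A))=\langle\Omega,A\Omega\rangle$ for $A\in\cA_R'$.
\item[(3)] For such vectors in $\Ran Q_j$, the state $\varphi_\xi=:\varphi_j$ does not depend on $\xi$.
If $B\in\fN$ and $\varphi_j(B^*B)=0$, then $BQ_j=0$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
(1) For $B\in\cN$, let $\bar B$ be a $\sigma$-weak cluster point of $\frac1T\int_0^T\alpha_t(B)\ud t$.
Then $\bar B\in\cC$, and $\varphi(B)=\varphi(\bar B)$ for every stationary $\varphi$.

(2) Let $\varphi$ be a weak-$*$ cluster point of the averages, among the states on $\cN$. It is
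invariant, and it has the stated restrictions to $\cC$ and, by \eqref{eps}, to $\cI$. Since
$(1-e^{-x})^2\le x$ for $x\ge0$, we have $\|(1-e^{-yP})\xi_t\|^2\le yp(E)$. Together with \eqref{key}
this gives
\[
\varphi(B^*B)^{1/2}\le\sqrt{yp(E)}+\big(\nu N\tau(B^*B)\big)^{\theta(y)/2}
\qquad(B\in\cN,\ \|B\|\le1,\ y>0).
\]
If a net $X_i\le1$ in $\cN$ decreases to $0$, then $\tau(X_i)\to0$, so
$\limsup\varphi(X_i)\le yp(E)$ for every $y>0$. Hence $\varphi$ is normal. By (1) the cluster point is
unique, so the averages converge on $\cN$, and on $\fN$ by translation.

(3) Independence of $\xi$ follows from (1), because $Q_j\cC Q_j=\C Q_j$. Let $S\le Q_j$ be the support
of $\varphi_j$ in $\cN$. For $t\ge0$ we have $\varphi_j(\alpha_t(S))=1$, so $S\le\alpha_t(S)$, that is,
$(1-S)e^{-itH}S=0$. As $H$ is bounded below, the F.~and M.~Riesz theorem extends this to all real $t$.
Thus $S\in\cC$, and $S=Q_j$ by minimality. This proves the last assertion for $B\in\cN$, and for
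$B\in\fN$ by translation.
\QED

\subsection{Positivity of the radiated energy}

Set $\beta_t(B)=e^{itH_+}Be^{-itH_+}=e^{-itD}\alpha_t(B)e^{itD}$. Since $e^{itD}\in\cC$, we have
$\beta_t(\cN_r)=\cN_{r+t}$. Each $\varphi_j$ is $\beta$-invariant, because
$\varphi_j(B)=\varphi_j(Q_jBQ_j)$. Choose $c_j>0$ with sum $1$ and put $\varphi=\sum_jc_j\varphi_j$. By
Lemma~\ref{lem:stat}, this state is faithful on $\fN$ and normal on each $\cN_r$.

Let $(\pi,\Psi)$ be the GNS representation of $(\fN,\varphi)$. The functionals $\varphi(B^*\cdot B)$,
$B\in\fN$, are normal on $\cN$, so $\pi$ is normal on $\cN$. Therefore $\pi(\cN)$ is a von Neumann algebra
for which $\Psi$ is separating, and
\begin{equation}\label{cyclic}
\pi(\cN)'\Psi\ \text{ is dense.}
\end{equation}
The formula $e^{itL}\pi(B)\Psi=\pi(\beta_t(B))\Psi$ defines a unitary group. It is strongly continuous
since $\varphi$ is normal on each $\cN_r$. Let $\mu_B$ be the spectral measure of $L$ in the vector
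$\pi(B)\Psi$, so that
\[
\varphi(B^*\beta_t(B))=\int e^{it\lambda}\ud\mu_B(\lambda).
\]

\begin{lemma}\label{lem:pos}
We have $L\ge0$.
\end{lemma}

\noindent{\bf Proof.}
Let $B\in\fN$, and let $h$ be a Schwartz function with $\int h(t)e^{it\lambda}\ud t=0$ for $\lambda\ge0$.
Pick a unit vector $\xi\in\Ran Q_j$ with energy at most $E(Q_j)+\epsilon$. Then
\[
\big|\langle\xi_s,B^*\beta_t(B)\xi_s\rangle-\langle B\xi_s,e^{itH_+}B\xi_s\rangle\big|
\le\epsilon|t|\,\|B\|^2 .
\]
The second term integrates to zero against $h$, because $H_+\ge0$. Averaging in $s$, we get
\[
\Big|\int h(t)\,\varphi_j(B^*\beta_t(B))\ud t\Big|\le\epsilon\|B\|^2\int|t\,h(t)|\ud t .
\]
The left side does not depend on $\epsilon$, so it vanishes. Summing over $j$ shows that $\mu_B$ is
carried by $[0,\infty)$.
\QED

The next lemma is a weak form of Borchers' theorem on half-sided translations \cite{Bo92}. We give a
direct proof.

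\begin{lemma}\label{lem:riesz}
Let $B\in\fN$.
\begin{enumerate}
\item[(1)] The measure $\mu_B$ is absolutely continuous on $(0,\infty)$.
\item[(2)] If $\mu_B$ is carried by $[\delta,\infty)$ for some $\delta>0$, then $B=0$.
\item[(3)] If $B\in\cM_+'$, then $\beta_t(B)=B$ for all $t$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
Replacing $B$ by some $\beta_s(B)$, we may assume that $B\in\cN$. Let $A\in\pi(\cN)'$. For $t\ge0$ it
commutes with $\pi(\beta_t(B))$, whence
\begin{equation}\label{halfline}
\langle A^*\Psi,e^{itL}\pi(B)\Psi\rangle=\langle\pi(B^*)\Psi,e^{-itL}A\Psi\rangle .
\end{equation}
By Lemma~\ref{lem:pos}, the two sides have the form $\int e^{it\lambda}\ud\mu^\pm(\lambda)$, with $\mu^+$
carried by $[0,\infty)$ and $\mu^-$ by $(-\infty,0]$. The F.~and M.~Riesz theorem applies to
$\mu^+-\mu^-$.

Thus $\mu^+(Z)=0$ for every Lebesgue null set $Z\subset(0,\infty)$. By \eqref{cyclic},
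$\one_Z(L)\pi(B)\Psi=0$, which is (1).

In case (2), $\mu^+$ is carried by $[\delta,\infty)$. So $\mu^+-\mu^-$ vanishes on $(0,\delta)$, hence
everywhere, and $\mu^+=0$. By \eqref{cyclic}, $\pi(B)\Psi=0$, and $B=0$ since $\varphi$ is faithful.

In case (3), $\beta_t(B)\in\cN$ for all real $t$, so \eqref{halfline} holds for all $t$. Then
$\mu^+=\mu^-$ is carried by $\{0\}$. By \eqref{cyclic}, $\pi(\beta_t(B)-B)\Psi=0$, and we use
faithfulness again.
\QED

\subsection{End of the proof of Theorem~\ref{th:abs}}

\noindent{\bf Proof of (b).}
By Lemma~\ref{lem:riesz}(3), $e^{itH_+}$ commutes with $\cM_+'$, so it belongs to $\cM_+$.

For the spectrum we add one uncoupled level. The operator $H\oplus P$ on
$\cH\oplus\cF=\C^{N+1}\otimes\cF$, with parity $\Gamma_0\oplus1$, satisfies (H1)--(H4). We mark the
corresponding objects with a tilde. The $Q_j$ remain minimal in $\widetilde\cC$. So is the projection
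$Q_*$ onto the new level, because $\bigcap_t\cA_t'=\C1$. As $E(Q_*)=0$, we get
$\widetilde H_+=H_+\oplus P$. The stationary state attached to $Q_*$ is given by the eigenvector
$\Omega_*=0\oplus\Omega$. Therefore, for $B\in\widetilde\fN$,
\[
\widetilde\varphi\big((BQ_*)^*\widetilde\beta_t(BQ_*)\big)
=c_*\langle B\Omega_*,e^{it\widetilde H_+}B\Omega_*\rangle,\qquad c_*>0 .
\]
By Lemma~\ref{lem:riesz}(1), the spectral measure of $\widetilde H_+$ in $B\Omega_*$ is absolutely
continuous on $(0,\infty)$. These vectors are dense, by \eqref{Nt} and $\bigcap_t\cA_t=\C1$.
\QED

\noindent{\bf Proof of (c).}
We know that $\cC\subset\cM_+'$. Let $A=\iota(A_0)$ with $A_0\in\cA_R'$, and let $j,\ell\in J$ satisfy
$\delta:=E(Q_\ell)-E(Q_j)>0$. The functions
\[
G(t)=\varphi_\ell\big(A^*Q_j\,\alpha_t(A)\big),\qquad
G^\perp(t)=\varphi_\ell\big(A^*(1-Q_j)\,\alpha_t(A)\big)
\]
are continuous and positive definite. By (H3) and Lemma~\ref{lem:stat}(2), their sum equals
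$\langle A_0\Omega,e^{itP}A_0\Omega\rangle$ for $t\ge0$, hence for all $t$. Since $P\ge0$, the positive
measure which represents $G$ is carried by $[0,\infty)$. Now $B=Q_jAQ_\ell\in\cN$ satisfies
\[
\varphi(B^*\beta_t(B))=c_\ell\,e^{it\delta}G(t),
\]
so $\mu_B$ is carried by $[\delta,\infty)$. Lemma~\ref{lem:riesz}(2) gives $B=0$.

Taking adjoints, we find that $Q_j\cI Q_\ell=\{0\}$ whenever $E(Q_j)\ne E(Q_\ell)$. So the spectral
projections of $D$ commute with $\cI$. Being conserved, they commute with $\cM_-$.
\QED

\noindent{\bf Proof of (d).}
Since $E_0=\inf_jE(Q_j)$, we have $D=E_0$. By (a), $J$ is finite, and $\dim\cC\le(\#J)^2$. By (b),
every element of $\cM_+'$ commutes with $H$, so $\cM_+'=\cC$.

Let $\xi$ be a unit vector of bounded energy. The normal functional
$\langle\xi,\cdot\,\xi\rangle-\varphi_\xi$ vanishes on $\cC=\bigcap_t\cN_t$. By Lemma~\ref{lem:mart},
\[
\|\langle\xi_t,\cdot\,\xi_t\rangle-\varphi_\xi\|_{\cN}
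=\|\langle\xi,\cdot\,\xi\rangle-\varphi_\xi\|_{\cN_t}\xrightarrow[t\to+\infty]{}0 .
\]
Convex combinations of such vector states are dense in trace norm. So for every $\varrho$, the states
$\Tr(\varrho\,\alpha_t(\cdot))$ converge in norm on $\cN$, and on each $\cN_r$ by translation. The limit
is stationary and agrees with $\varrho$ on $\cC$. By Lemma~\ref{lem:stat}(1), this determines it.

Finally, $\Pi=\one_{H\le E_0+1/\ell}$ commutes with $\cC$, and $\Pi Q_j\ne0$ for all $j$. Thus $\cC$ acts
faithfully on $\Ran\Pi$. Being finite dimensional, it has all its states given by density operators
carried by $\Ran\Pi$. Take one which agrees with $\varrho$ on $\cC$. It has the same limit as $\varrho$,
and we define $\varrho_\ell$ by letting it evolve until it is $1/\ell$-close to this limit on
$\cN_{-\ell}$.
\QED

\section{The wave field}\label{sec:wave}

We return to \eqref{defH}, with $\Gamma=1$ and $\Gamma_0=1$, and we set
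\[
\cA_t=\big\{W(e^{is|k|}f),\ f\in\fd(r),\ r>0,\ s+r\le t\big\}''.
\]
By \eqref{huygens}, $\cA_t'$ contains $W(e^{is|k|}f)$ when $f\in\fd(r)$ and $s-r\ge t$. In particular
\begin{equation}\label{local}
W(f)\in\cA_r\cap\cA_{-r}'\quad\text{for }f\in\fd(r).
\end{equation}
This gives (H2), by irreducibility of the Weyl operators. The $\Phi(v_a)$ commute with each other,
so $K=\Hfree+\sum_aV_a\otimes\Phi(v_a)$ defines a self-adjoint operator. By \eqref{local},
$e^{isK}\in M_N\otimes(\cA_R\cap\cA_{-R}')$, and Remark~\ref{rmk:trotter} gives (H3).
Lemma~\ref{lem:energy} gives (H4), with
\begin{equation}\label{pE}
p(E_0+\epsilon)\le\big(\sv+\sqrt{\sv^2+\epsilon}\big)^2 .
\end{equation}
For $f\in\fd$ and large $t$ we have $W(f_t)\in\cO$ and $W(f_{-t})\in\cI$, so $W_\pm(f)\in\cM_\pm$.
Conversely, each generator $W(g)$ of $\cO$ equals $W_+(g)$, by (H3). Hence
$\cM_+=\{W_+(f),\ f\in\fd\}''$.

\subsection{Absence of dark modes}

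We must show that $D$ is scalar. We first check that a source which is switched on, or off, at a
finite time always radiates.

\begin{lemma}\label{lem:source}
Assume \eqref{hyp_sig}. Let $u_1,\dots,u_m\in L^\infty(\R)$ vanish on a common half-line, and suppose
that $\sum_a\int\gamma_{a,f}\,u_a\ud s=0$ for all $f\in\fd$. Then all the $u_a$ vanish.
\end{lemma}

\noindent{\bf Proof.}
Replacing $f$ by $f_{-t}$ gives $\sum_a\int\gamma_{a,f}(s-t)u_a(s)\ud s=0$ for all $t$. Hence, for $z$ in
the half-plane where the integrals converge,
\[
\sum_a\widehat\gamma_{a,f}(z)\int e^{izs}u_a(s)\ud s=0,\qquad
\widehat\gamma_{a,f}(z)=\int e^{-izs}\gamma_{a,f}(s)\ud s .
\]
The functions $\widehat\gamma_{a,f}$ are entire. For $\omega>0$, we have
$\widehat\gamma_{a,f}(\omega)=-i(2\pi)^{-2}\int_{|k|=\omega}\bar f\,v_a$, with the surface measure.

Take $\omega$ as in \eqref{hyp_sig}. A linear combination of the $v_a$ which is orthogonal to all
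$f\in\fd$ on this sphere defines a surface measure with zero Fourier transform, so it is the trivial
combination. Thus there are $f^1,\dots,f^m\in\fd$ such that $\det(\widehat\gamma_{a,f^b})$ does not vanish
at $\omega$. This determinant has isolated zeros, so the Laplace transforms of the $u_a$ vanish.
\QED

\begin{proposition}\label{prop:dark}
Under \eqref{hyp_sig} and \eqref{hyp_irr}, the operator $D$ is scalar.
\end{proposition}

\noindent{\bf Proof.}
Let $\cD=\{W_+(f),W_-(f),\ f\in\fd\}'$. This von Neumann algebra is $\alpha$-invariant and contained in
$\cM_+'$. By Theorem~\ref{th:abs}(c), it contains the spectral projections of $D$. By \eqref{Phipm},
each $X\in\cD$ preserves $\Dom(\Phi(f))$, and on this domain
\begin{equation}\label{comm}
[\Phi(f),X]=-[T_+(f),X]=-[T_-(f),X].
\end{equation}
In particular,
\begin{equation}\label{norad}
\sum_a\int_\R\gamma_{a,f}(s)\,[\alpha_s(V_a),X]\ud s=0\qquad(f\in\fd).
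\end{equation}

{\it Step 1: The $V_a$ act on $\cD$ by derivations.}
Let $X\in\cD$ and $A=W_\pm(g)$, $g\in\fd$. For large $\pm s$ we have $A=\alpha_s(W(g_s))$, so $A$ commutes
with $\alpha_s(V_a)$. It also commutes with $X$. The matrix elements of $[[\alpha_s(V_a),X],A]$ thus
vanish on a half-line. By \eqref{norad} and Lemma~\ref{lem:source}, they vanish for all $s$. Hence
$[V_a,X]\in\cD$.

The Kadison--Sakai theorem provides $Y_a\in\cD$ with $V_a-Y_a\in\cD'$. Passing to the real part, we may
take $Y_a$ self-adjoint.

{\it Step 2: The $Y_a$ are conserved.}
Set
\[
Y(f)=\sum_a\int_0^\infty\gamma_{a,f}(s)\,\alpha_s(Y_a)\ud s\in\cD .
\]
Then $T_+(f)-Y(f)\in\cD'$. By \eqref{comm}, the self-adjoint operator $\Phi(f)+Y(f)$ commutes with $\cD$,
and in particular with $Y(f)$. It follows that
\[
W(f)XW(f)^*=e^{-iY(f)}Xe^{iY(f)}\qquad(X\in\cD).
\]
Weyl operators commute up to a phase, so these automorphisms of $\cD$ commute with each other. By
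differentiation, $[Y(f),Y(g)]$ is central in $\cD$. Then
\[
e^{isY(f)}Y(g)e^{-isY(f)}=Y(g)+is[Y(f),Y(g)],
\]
and since the left side is bounded in $s$, we get $[Y(f),Y(g)]=0$.

Applying Lemma~\ref{lem:source} twice, we find that $\alpha_s(Y_a)$ and $\alpha_{s'}(Y_b)$ commute for
$s,s'\ge0$, hence for all $s,s'$. They generate an abelian $\alpha$-invariant algebra, on which $\alpha$
is trivial by the Borchers--Arveson theorem. So $Y_a\in\cC$.

{\it Step 3: Conclusion.}
Let $Z$ be a spectral projection of $D$. It lies in $\cD$ and is central in $\cC$, so
$[V_a,Z]=[Y_a,Z]=0$. Being conserved, $Z$ commutes with all $\alpha_s(V_a)$, and by \eqref{comm} with all
$W(f)$. Therefore $Z\in M_N\otimes1$. As it commutes with $H$ and the $V_a$, it commutes with $\Hfree$.
By \eqref{hyp_irr}, it is scalar.
\QED

\subsection{Proofs of the results of Section~\ref{sec:results}}

\noindent{\bf Proof of Theorem~\ref{th:main}.}
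Theorem~\ref{th:abs} applies with $D=E_0$ and $H_+=H-E_0$. Part (b) gives (iii). Part (d) gives (ii),
since $\fL(r)\subset\cN_{R-r}$ for $r\ge R$, by \eqref{Nt} and \eqref{local}.

The finite dimensional algebra $\cM_+'=\cC$ has the form $\bigoplus_sM_{d_s}\otimes1$, with
$\sum_sd_s=\#J$. Hence $\cM_+$ consists of all operators $\bigoplus_s1\otimes B_s$, with $B_s$ bounded on
$\cH_s$. This says that the $W_s$ are irreducible and inequivalent. The form of $H$ follows from
$e^{itH}\in\cM_+$ and $E(Q_j)=E_0$. The bound on $d$ is (a), combined with \eqref{pE} as $\epsilon\to0$.

Suppose that $H_s$ has an eigenvector, and let $\Psi_0$ be a corresponding normalized eigenvector of $H$.
For $A\in\cA_{-R}$, by (H2), (H3) and Lemma~\ref{lem:mart},
\[
\langle\Psi_0,A\Psi_0\rangle=\langle\Psi_0,\alpha^0_{-t}(A)\Psi_0\rangle
\xrightarrow[t\to+\infty]{}\langle\Omega,A\Omega\rangle .
\]
Taking $A=W(f_t)$ with $t$ large gives $\langle\Psi_0,W_+(f)\Psi_0\rangle=\langle\Omega,W(f)\Omega\rangle$.
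Being irreducible, $W_s$ is the Fock representation. Conversely, if $W_s$ is the Fock representation,
then $H_s$ and $P$ implement the same automorphisms. They differ by a constant, and the vacuum is an
eigenvector.
\QED

\noindent{\bf Proof of Corollary~\ref{cor:schr}.}
Choose $\xi^j\ne0$ in $\Ran Q_j$ with energy at most $E_0+\delta$. The projection onto the closure of
$\cM_+\xi^j$ belongs to $\cM_+'=\cC$ and is dominated by $Q_j$, so it equals $Q_j$. Thus the finite sums
$\sum z_{j\ell}W_+(f^{j\ell})\xi^j$ are dense. Finally, $e^{-itH}W_+(f)=W(f_t)e^{-itH}$ for large $t$.
\QED

\noindent{\bf Proof of Corollary~\ref{cor:rho}.}
Convergence is Theorem~\ref{th:main}(ii) restricted to $M_N$. Let the $\varrho_\ell$ approximate the
limit as in Definition~\ref{def:gs}. Lemma~\ref{lem:energy} gives the bound on $\Tr(\rho^\infty\Hfree)$.
For a Hermitian matrix $B$,
\[
E_0(\Hfree+B)\le\lim_{\ell\to\infty}\Tr\big(\varrho_\ell(H+B)\big)=E_0(\Hfree)+\Tr(\rho^\infty B).
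\]
So $\rho^\infty$ is a supergradient of the concave function $E_0$, which is differentiable almost
everywhere.
\QED

\noindent{\bf Proof of Corollary~\ref{cor:weak}.}
Let $\chi$ project onto $e_0$, and let $\xi\in\Ran Q_j$ be a unit vector with energy at most
$E_0+\epsilon$. By Lemma~\ref{lem:energy},
\[
\|Q_je^{-2RP}\chi\xi_t\|\ge\langle\chi\xi_t,e^{-2RP}\chi\xi_t\rangle
\ge1-\frac{\sv^2+\epsilon}{\omega_1-\omega_0}-2R\,p(E_0+\epsilon).
\]
Use \eqref{key} with $n=\nu=1$ and $y=2R$, so that $\theta=1/4$. Let $t\to\infty$ and then
$\epsilon\to0$. Denoting by $x$ the left side of \eqref{small}, we obtain
\[
\|Q_j(e_0\otimes\Omega)\|^2\ge(1-x)^8\ge1-8x>\tfrac12 .
\]
These numbers sum to $1$ over $j$, so $d=1$. If $\Psi_0$ is an eigenvector, we have seen that it is a Fock
vacuum for $W_+$, and by (iii) its eigenvalue is $E_0$. The wave operator is therefore isometric and
intertwines $E_0+P$ with $H$. It is onto by irreducibility. Time reversal gives the result for $W_-$.
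\QED

\section{The Kondo and Anderson models}\label{sec:fermi}

We now take for the environment $m$ fermion fields $c_a(f)$, $f\in L^2(\R)$, antilinear in $f$, which move
to the right at unit speed. This is the usual description of metallic leads near the Fermi level. Let
$\cF$ be the Fock space built on the Fermi sea $\Omega$, in which the negative momenta are filled. The
free Hamiltonian $P\ge0$ satisfies
\[
P\Omega=0,\qquad e^{-itP}c_a(f)e^{itP}=c_a(f_t),\qquad f_t=f(\cdot-t).
\]
Let $\Gamma$ be the fermion parity on $\cF$, and $\Gamma_0$ the parity of the impurity.

The contact is described by a normalized $g\in L^2(\R)$ supported in $[-R,R]$. We consider $H=P+K$, where
$K$ is a self-adjoint polynomial in the $c_a(g)\Gamma$ and their adjoints, with coefficients in $M_N$,
which commutes with $\Gamma_0\otimes\Gamma$. The main examples, with $\lambda\in\R\setminus\{0\}$, are as
follows.
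\begin{itemize}
\item The Anderson model. Here $\C^N=\C^4$ carries two fermions $b_1,b_2$, with $n_a=b_a^*b_a$, and
\[
K=\epsilon_1n_1+\epsilon_2n_2+Un_1n_2
+\lambda\sum_{a=1}^2\big(b_a^*\otimes\Gamma c_a(g)+b_a\otimes c_a(g)^*\Gamma\big).
\]
\item The Kondo model with any spin $\vec S$ and any number of channels $\mu$. Here $\Gamma_0=1$ and
\[
K=\lambda\sum_{\mu}\sum_{a,b=1}^2\vec S\cdot\vec s_{ab}\otimes c_{a\mu}(g)^*c_{b\mu}(g),
\]
where $\vec s$ denotes the spin $\frac12$ matrices.
\end{itemize}
In both cases only scalar matrices commute with $K$.

For compactly supported $f$, the operator $\alpha_t(c_a(f_t))$ is constant for large $\pm t$. Its value
is the asymptotic field $c_{a,\pm}(f)$. We let $\fL(r)$ be generated by $M_N$ and the $c_a(f)\Gamma$ with
$f$ supported in $[-r,r]$. It contains all even observables located in this interval.

\begin{theo}\label{th:fermi}
Assume that $\widehat g$ has no real zero, and that only scalar matrices commute with $K$. Then
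assertions (i), (ii) and (iii) of Theorem~\ref{th:main} hold, with the fields $c_{a,+}(f)$ and the
anticommutation relations in place of $W_+(f)$ and the Weyl relations, and with
\[
d\le2N^2\exp(8\pi R\|K\|).
\]
\end{theo}

A multiple of $e^{-x}\one_{[-R,R]}(x)$ is an admissible $g$. There is no restriction on the size or
the sign of $\lambda$ and $U$.

\medskip
\noindent{\bf Proof.}
Let $\cA_t$ be generated by the $c_a(f)$ with $f$ supported in $[-t,\infty)$. Its commutant contains the
$c_a(f)\Gamma$ with $f$ supported in $(-\infty,-t]$. The $c_a(f)$ with compactly supported $f$ act
irreducibly. So do the $c_a(f)\Gamma$, which are obtained from them, up to a phase, by conjugation with
$e^{i\pi\Gamma/4}$. This gives (H2).

The $c_a(g)\Gamma$ commute with $\cA_{-R}$, so $K$ commutes with $\cO$. Let $A\in\cA_R'$. If $A$ is even,
it commutes with the $c_a(g)\Gamma$ and their adjoints. If $A$ is odd, then $A\Gamma$ does, and
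$\iota(A)=(1\otimes A\Gamma)(\Gamma_0\otimes\Gamma)$. So $K$ commutes with $\cI$, and (H3) holds by
Remark~\ref{rmk:trotter}. Since $E_0\le\|K\|$, (H4) holds with $p(E_0+\epsilon)\le2\|K\|+\epsilon$.
As before, $\cM_+$ is generated by the $c_{a,+}(f)$, while $\cM_-$ contains the
$c_{a,-}(f)(\Gamma_0\otimes\Gamma)$.

Let $Z$ be a spectral projection of $D$. The unitary $\Gamma_0\otimes\Gamma$ commutes with $H$ and
normalizes $\cN$. It therefore commutes with $Z$, by the uniqueness of $D$ in Theorem~\ref{th:abs}(a).
By Theorem~\ref{th:abs}(c), $Z$ then commutes with all $c_{a,\pm}(f)$. Next, $K$ commutes with $c_a(f)$
when $f\perp g$, so that
\begin{equation}\label{cpm}
c_{a,\pm}(f)=c_a(f)+\int_0^{\pm\infty}\langle f_s,g\rangle\,\alpha_s(O_a)\ud s,\qquad O_a=i[K,c_a(g)].
\end{equation}
Taking for $f$ the translates of $g$, we get
\[
\int_\R\langle g_{s-t},g\rangle\,\alpha_s([O_a,Z])\ud s=0\qquad\text{for all }t .
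\]
The kernel is integrable, and its Fourier transform is $|\widehat g|^2>0$. By Wiener's Tauberian theorem
its translates span a dense subspace of $L^1(\R)$. Hence $[O_a,Z]=0$. By \eqref{cpm}, $Z$ commutes with
all $c_a(f)$, so $Z\in M_N\otimes1$. It commutes with $K$, so it is scalar.

Thus $D$ is scalar. The proof of Theorem~\ref{th:main} now applies unchanged, with $\nu=2$ and with
polynomials in the $c_a(f)$, $c_a(f)^*$ in place of the Weyl operators.
\QED

\section{Comments}\label{sec:comm}

\subsection{Comparison with the classical field}

The V-systems and the ladders of \cite{Go} have a connected transition graph. Theorem~\ref{th:main}
therefore applies to them, with the form function used there and any wave speed. With $\hbar$ and $c$
restored, and levels $\hbar\omega_j$, condition \eqref{small} reads
\[
\frac{\kappa\|V\|^2}{\hbar}\Big(\frac1{\omega_1-\omega_0}+\frac{8R}c\Big)<\frac18 ,
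\]
which has the same nature as the weak coupling condition of \cite{Go}. Under it, all initial states lead
to one and the same matrix $\rho^\infty$. By Corollary~\ref{cor:rho}, its excited populations add up to
at most $\kappa\|V\|^2/(2\hbar(\omega_1-\omega_0))$. The oscillating coherences of mixed states and the
dark solutions of the ladder are thus both removed by quantizing the field. Our results say nothing new
on the classical system \eqref{classical} itself.

\subsection{On the form of the statement}

Some condition like \eqref{hyp_irr} is needed for relaxation, as the case $V=0$ shows. Without it,
parts (a)--(c) of Theorem~\ref{th:abs} still hold. Non-Fock representations cannot be avoided either.
By Theorem~\ref{th:main}(i), none of the $W_s$ is of Fock type when $H$ has no eigenvector. This occurs
already for $N=1$, $V\neq0$ and $\int\sigma\ne0$ \cite{De}, and the absence of a ground state for the
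strongly coupled two-level model is the subject of \cite{BHKP}. In view of the two ground states of
\cite{Sp89}, one expects $d=2$ in the localized phase.

\subsection{What is left open}

We have not computed $d$ beyond \eqref{small}. We have not identified the representations $W_s$ which
are not of Fock type, and in particular we do not decide whether they are coherent, as in \cite{DG04}.
The method gives no rate of convergence. Finally, it uses the compact support of the form functions
through the exact identity (H3), and form functions with tails would need a further argument.

\end{document}
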